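\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{assumption}[proposition]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Cc}{C_c^\infty(\overline\Omega)}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Internal tides over supercritical topography]{Internal tides over supercritical topography:\\ limiting absorption and vanishing viscosity}
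\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study internal gravity waves driven by a periodic force in a two-dimensional channel. The existing rigorous theory is inviscid and requires the bottom to be less steep than the wave rays. We treat smooth ridges and continental slopes of any height and steepness, damped either by friction or by viscosity with no-slip walls.

At every frequency between zero and the buoyancy frequency, the dissipation is bounded uniformly in the damping, and the Poincar\'e operator has purely absolutely continuous spectrum. If the rays have finite order of contact with the bottom, which is true for an open set of frequencies of full measure, the inviscid problem has exactly one outgoing solution of finite energy flux. This solution is the limit of the damped ones, and the dissipation converges to the power it radiates. We also obtain a unitary scattering matrix and the square-root profile of the beams emitted where a ray grazes the bottom. The proof uses wave beams, corrected by boundary layers, as test functions.
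\end{abstract}

\tableofcontents

\section{Introduction}
We consider the time-harmonic linearized Boussinesq system
\begin{equation}\label{eq:system}
\begin{aligned}
(\sigma-i\lambda)u-b\,e_2+\nabla p-\nu\Delta u&=f,\\
(\sigma-i\lambda)b+u_2-\kappa\Delta b&=0,\qquad \nabla\cdot u=0,
\end{aligned}
\end{equation}
in the channel
\[
\Omega=\{(x,y)\in\R^2:\ -d(x)<y<0\}.
\]
The depth $d>0$ is smooth, equal to a constant $d_l$ for $x\le -R$ and to a constant $d_r$ for $x\ge R$. The buoyancy frequency is $1$, and the time factor is $e^{-i\lambda t}$ with $0<\lambda<1$. The force $f$ is smooth up to the boundary and has bounded support. There are two regimes of damping, each with a small parameter $\eps$:
\begin{itemize}
\item[(F)] \emph{friction}: $\sigma=\eps>0$, $\nu=\kappa=0$, and $u$ is tangent to $\de\Omega$;
\item[(V)] \emph{viscosity}: $\sigma=0$, $\nu=\eps^2>0$, $0\le\kappa\le\kappa_0\nu$ with $\kappa_0$ fixed, $u=0$ on $\de\Omega$, and $\de_nb=0$ on $\de\Omega$ if $\kappa>0$.
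\end{itemize}
Our aim is to identify the limit $\eps\to0$ when the bottom is steep. The results are stated in Section \ref{sec:results}. We first describe the model, the method and the earlier work.

\subsection*{From the Boussinesq system to the Poincar\'e equation}
Write $u=(-\de_y\psi,\de_x\psi)$ and $z=\lambda+i\sigma$. The weak form of \eqref{eq:system} is
\begin{align}
\int_\Omega\big(-iz\nabla\psi\cdot\nabla\varphi-b\,\de_x\varphi+\nu\Delta\psi\,\Delta\varphi\big)&=-\int_\Omega(\curl f)\,\varphi,\label{eq:w1}\\
\int_\Omega\big(-iz\,bq+q\,\de_x\psi+\kappa\nabla b\cdot\nabla q\big)&=0.\label{eq:w2}
\end{align}
Here $\psi,\varphi\in H^1_0(\Omega)$ in regime (F) and $\psi,\varphi\in H_0^2(\Omega)$ in regime (V). We take $b,q\in L^2$ if $\kappa=0$ and $b,q\in H^1$ if $\kappa>0$.

For $\varphi=\bar\psi$ and $q=\bar b$, the sum of the left-hand sides has real part
\[
\D=\int_\Omega e(\psi,b),\qquad e(\psi,b):=\sigma(|\nabla\psi|^2+|b|^2)+\nu|\Delta\psi|^2+\kappa|\nabla b|^2,
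\]
and imaginary part $-\lambda(\|\nabla\psi\|^2+\|b\|^2)+O(\|\nabla\psi\|\|b\|)$. By the Poincar\'e inequality and the Lax--Milgram lemma there is a unique solution for each $\eps>0$. Its \emph{dissipation} $\D$ equals the power of the force:
\begin{equation}\label{eq:energy}
\D=-\Re\int_\Omega(\curl f)\,\bar\psi .
\end{equation}

Without damping, eliminating $b$ gives the Poincar\'e equation
\begin{equation}\label{eq:P}
P\psi:=\mu^2\de_x^2\psi-\lambda^2\de_y^2\psi=g,\qquad \psi|_{\de\Omega}=0,
\end{equation}
where $\mu=\sqrt{1-\lambda^2}$ and $g=-i\lambda\curl f$. Every $g\in\Cc$ arises in this way. For a tide with prescribed volume flux, the total stream function is a multiple of $y/d+\psi$, with $g=-P(y/d)$.

The equation is hyperbolic. Its characteristics have slopes $\pm c$, where $c=\lambda/\mu$. The bottom is \emph{subcritical}, \emph{critical} or \emph{supercritical} at a point according as $|d'|<c$, $|d'|=c$ or $|d'|>c$ there. Every non-flat bottom has supercritical parts at low enough frequencies.

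\subsection*{The role of beams}
In the coordinates $\ell_\pm=x\pm y/c$ we have $P=4\mu^2\de_{\ell_+}\de_{\ell_-}$. Thus any function of $\ell_+$ alone, or of $\ell_-$ alone, solves $P\psi=0$. Such a \emph{beam} is a superposition of plane waves with one direction and many wavelengths.

Bianchini and Paul \cite{BP} used beams to describe near-critical reflection from a flat slope. They observed that spreading the wavelengths localizes the wave in space and gives finite energy. They then restored the boundary conditions with boundary layers, and compared the result with the true solution through the energy inequality.

We take these three ideas from \cite{BP}, and apply them to test functions. Over a steep ridge the physical solution is singular and is not known in advance, so it is hard to approximate. However, \eqref{eq:P} has \emph{smooth} solutions made of beams, provided that waves may come in from infinity. Localizing their profiles at distance $1/\eps$ gives exact inviscid solutions of finite energy. A layer of width $\nu^{1/2}$ makes them admissible in \eqref{eq:w1}, at a cost controlled by $\D$. The near-critical layers of the true solution never have to be resolved.

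\subsection*{Earlier work and contribution of this paper}
Supercritical topography is a main source of internal tides in the ocean; see the review \cite{GK}. The physical literature includes the analysis of Baines \cite{Ba71,Ba74}, the integral equation computations of \cite{PLY,BaP}, and the experiments of \cite{GD}. Square-root singularities on tangent rays are classical there, and appear in Hurley's explicit solution for an elliptic cylinder \cite{Hu}. The principle that the limiting dissipation should not depend on the kind of damping was derived formally for wave attractors by Ogilvie \cite{Og}.

The closest rigorous results are those of Li, Wang and Wunsch. They constructed outgoing solutions and the scattering matrix in a channel \cite{LWW1}, and then proved a limiting absorption principle and described the long-time evolution \cite{LWW2}. Both papers are inviscid and assume that the whole bottom is subcritical.

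In bounded domains, Dyatlov, Wang and Zworski \cite{DWZ} proved limiting absorption under a Morse--Smale condition, and Colin de Verdi\`ere and Li \cite{CL} treated ergodic ray dynamics. J\'ez\'equel and Wang \cite{JW} proved uniform solvability at low viscosity in analytic Morse--Smale domains. The geometric hypothesis of these three papers excludes rays that graze the boundary. Near-critical reflection from an infinite flat slope is treated in \cite{BDS,BP}.

Here grazing rays and supercritical reflections are allowed. To our knowledge, these are the first theorems on limiting absorption and on the radiation condition for a general class of supercritical bottoms. We know of no earlier proof of the no-slip limit even over a subcritical bottom.

Some of our tools are classical. The functional equation \eqref{eq:rec} goes back at least to Manton and Mysak \cite{MM}. The layer in Proposition \ref{prop:cons} is a cutoff in the spirit of Kato \cite{Ka}. The gluing in Section \ref{sec:graze} is an elementary case of conformal welding.

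\subsection*{Notation and conventions}
\begin{itemize}
\item Functions in $\Cc$ are smooth up to the boundary and have bounded support. They need not vanish on $\de\Omega$.
\item $\|\cdot\|$ is the norm of $L^2(\Omega)$, and $A\lesssim B$ means $A\le CB$ with $C$ independent of $\eps$.
\item We enlarge $R$ so that $f$ and $g$ are supported in $|x|<R$. The regions $x<-R$ and $x>R$ are the left and right \emph{ends}.
\item On the lid $\ell_+=\ell_-=x$. On the bottom $\ell_+=\alpha(x)$ and $\ell_-=\beta(x)$, where
\[
\alpha(x)=x-d(x)/c,\qquad\beta(x)=x+d(x)/c .
\]
\end{itemize}

\section{Main results}\label{sec:results}

\begin{definition}[Rays]
A \emph{chord} of the family $\pm$ is a connected component of $\Omega\cap\{\ell_\pm=\text{const}\}$. Exactly one chord of each family ends at a non-critical boundary point. A \emph{ray} is a maximal sequence of chords joined at such points. A ray and its chords are \emph{singular} if the ray ends at a critical point, and \emph{regular} otherwise. We write $\mathcal K$ for the union of the closures of the singular chords.
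\end{definition}

\begin{definition}[Outgoing solutions]
A \emph{weak solution} of \eqref{eq:P} is a function $\psi\in L^2_{\rm loc}(\Ob)$ such that
\begin{equation}\label{eq:weak}
\int_\Omega\psi\,P\varphi=\int_\Omega g\varphi\qquad\text{for all }\varphi\in\Cc\text{ with }\varphi|_{\de\Omega}=0 .
\end{equation}
Testing with functions $\eta(x)\sin(n\pi y/d_r)$ shows that in the right end
\begin{equation}\label{eq:modes}
\psi=\sum_{n\in\mathbb Z\setminus\{0\}}a_n^r\,e^{ik_nx}\sin(k_ny/c)=\Phi^r(\ell_+)-\Phi^r(\ell_-),
\end{equation}
where $k_n=n\pi c/d_r$ and $\Phi^r(t)=\frac1{2i}\sum_na_n^re^{ik_nt}$. The same holds in the left end with $r$ replaced by $l$. The amplitudes $a^r_n$ and $a^l_{-n}$ with $n>0$ are \emph{outgoing}, and the others are \emph{incoming}. We set
\[
\F(\psi)=\sum_n|n|\big(|a_n^r|^2+|a_n^l|^2\big),\qquad
[\psi,\varphi]=\sum_nn\Big(a_n^r(\psi)\overline{a_n^r(\varphi)}-a_n^l(\psi)\overline{a_n^l(\varphi)}\Big).
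\]
The solution has \emph{finite flux} if $\F(\psi)<\infty$, that is, if the periodic profiles $\Phi^l,\Phi^r$ are in $H^{1/2}$. It is \emph{outgoing} if it has finite flux and its incoming amplitudes vanish.
\end{definition}

\begin{assumption}[Topography and frequency]
We use two conditions.
\begin{itemize}
\item[(N)] There is $x_0$ such that $d'<c$ on $(-\infty,x_0]$ and $d'>-c$ on $[x_0,\infty)$.
\item[(T)] All zeros of $d'-c$ and of $d'+c$ have finite order.
\end{itemize}
We call the bottom a \emph{ridge} if, for some $x_0$, $d'\le0$ on $(-\infty,x_0]$ and $d'\ge0$ on $[x_0,\infty)$. This includes monotone continental slopes.
\end{assumption}

\begin{remark}
Both conditions are open in $\lambda$, and both hold for subcritical bottoms. A ridge satisfies (N) at every frequency, however steep it is. By Sard's theorem, any smooth bottom satisfies (T) at almost every frequency. If $d$ is analytic on an open interval and locally constant outside it, (T) holds at every frequency. Under (T) there are finitely many critical points.
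\end{remark}

The \emph{Poincar\'e operator} is the self-adjoint operator $\mathsf P$ on $H^1_0(\Omega)$, with norm $\|\nabla\cdot\|$, defined by $\int\nabla\mathsf P\psi\cdot\nabla\bar\varphi=\int\de_x\psi\,\de_x\bar\varphi$. It satisfies $0\le\mathsf P\le1$.

\begin{theorem}[Uniform bounds and spectrum]\label{thm:bounds}
Let $J\subset(0,1)$ be a compact set of frequencies satisfying {\rm(N)}, and let $X\ge R$. There are $C,\eps_0>0$ such that, in both regimes, for $\lambda\in J$, $0<\eps\le\eps_0$, and all smooth $f,\gamma$ supported in $|x|\le X$,
\begin{equation}\label{eq:bounds}
\D\le C\|f\|_{C^3}^2,\qquad\Big|\int_\Omega\psi\gamma\Big|\le C\|f\|_{C^3}\|\gamma\|_{C^2}.
\end{equation}
The spectrum of $\mathsf P$ is purely absolutely continuous on $\{\lambda^2:\text{\rm(N) holds}\}$. Over a ridge, $\mathsf P$ has no eigenvalues and no singular continuous spectrum.
\end{theorem}

\begin{theorem}[Radiation condition and scattering]\label{thm:rad}
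Assume {\rm(N)} and {\rm(T)}.

$(i)$ For each $g\in\Cc$, equation \eqref{eq:P} has exactly one outgoing solution $\psi_\lambda$. It is smooth on $\Ob\setminus\mathcal K$, and
\begin{equation}\label{eq:conv}
\mathcal C(\lambda):=\frac1\lambda\Im\int_\Omega g\,\overline{\psi_\lambda}=\frac{\pi\mu}2\sum_{n\ge1}n\big(|a_n^r|^2+|a_{-n}^l|^2\big).
\end{equation}

$(ii)$ For any incoming amplitudes that are square summable with weight $|n|$, the equation $P\psi=0$ has exactly one finite-flux weak solution with these incoming amplitudes. The map from incoming to outgoing amplitudes is unitary for this weight.
\end{theorem}

\begin{theorem}[Limiting absorption and vanishing viscosity]\label{thm:limit}
Assume {\rm(N)} and {\rm(T)} at $\lambda$. Let $(\psi_j,b_j)$ solve \eqref{eq:w1}--\eqref{eq:w2} in either regime, with a fixed force $f$ and parameters $\lambda_j\to\lambda$, $\eps_j\to0$. Then, for all $\gamma\in\Cc$ and $X>0$,
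\[
\int_\Omega\psi_j\gamma\to\int_\Omega\psi_\lambda\gamma,\qquad\D_j\to\mathcal C(\lambda),\qquad\int_{\Omega\cap\{|x|<X\}}e(\psi_j,b_j)\to0 .
\]
\end{theorem}

So the limiting power does not depend on the damping mechanism or on the Prandtl number. All of it is radiated, and none is lost at the critical points.

\begin{corollary}[Conversion rate]\label{cor:rate}
Assume {\rm(N)} and {\rm(T)}. Let $(u,b)(t)$ solve the undamped linear Boussinesq equations with force $fe^{-i\lambda t}$ and zero initial data. Then $\frac12(\|u(t)\|^2+\|b(t)\|^2)=\mathcal C(\lambda)\,t+o(t)$ as $t\to\infty$.
\end{corollary}

Finally we describe the beams. A \emph{grazing point} is a critical point $\mathbf x_*=(x_*,-d(x_*))$ with $d''(x_*)>0$. Three chords end there, two tangent and one transversal. We call $\mathbf x_*$ \emph{isolated} if none of the three rays leaving it meets a critical point again. For example, on a monotone slope with exactly two critical points, both nondegenerate, the upper one is an isolated grazing point. By symmetry we may suppose that $d'(x_*)=-c$.

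\begin{theorem}[Singular beams]\label{thm:beam}
Assume {\rm(N)} and {\rm(T)}. Let $\mathbf x_*$ be an isolated grazing point with $d'(x_*)=-c$, and put $s=\beta(x_*)-\ell_-$. There are smooth functions $\psi_{\rm reg}$ and $A$ such that, in a neighborhood of $\mathbf x_*$ in $\Ob$,
\begin{equation}\label{eq:sqrt}
\psi_\lambda=\psi_{\rm reg}+A(s)\,(s\mp i0)^{1/2}\qquad\text{for }\pm(x-x_*)\ge0 .
\end{equation}
The linear functional $g\mapsto A(0)$ is not identically zero. If $A(0)\ne0$, then $\psi_\lambda$ has infinite kinetic energy near $\mathbf x_*$, and the kinetic energy of the damped solutions near $\mathbf x_*$ tends to infinity.
\end{theorem}

\begin{remark}[Condition (N) cannot simply be dropped]
Consider a symmetric trench containing the rhombus with vertices $(0,0)$, $(0,-D)$ and $(\pm D/2c,-D/2)$. Suppose that the bottom passes through the last three vertices, is horizontal near the lowest one, and is straight and supercritical near the two lateral ones. The two lateral reflections rescale a beam by reciprocal factors. Hence all nearby rays are closed, and any thin beam along them is an eigenfunction of $\mathsf P$. For attractors between two ridges, see \cite{EYBP}.
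\end{remark}

\begin{remark}[What is not proved]
If a whole segment of the bottom is critical, Theorem \ref{thm:bounds} still applies, but we do not identify the limit. The convergence in Theorem \ref{thm:limit} is weak and comes without a rate. For subcritical bottoms, the description of the evolution in \cite{LWW2} is finer than Corollary \ref{cor:rate}.
\end{remark}

\subsection*{Plan of the paper}
Section \ref{sec:inv} constructs smooth inviscid solutions and proves conservation of the flux. Section \ref{sec:damp} treats the damped system and proves Theorems \ref{thm:bounds}, \ref{thm:rad} and \ref{thm:limit} and Corollary \ref{cor:rate}. Theorem \ref{thm:beam} is proved in Section \ref{sec:graze}. Two geometric lemmas are proved in the appendices.

\section{Inviscid analysis}\label{sec:inv}

\subsection{Smooth solutions made of beams}
If no radiation condition is imposed, critical points need not create singularities.

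\begin{proposition}[Test beams]\label{prop:smooth}
Assume {\rm(N)}, and let $X\ge R$. For each $\gamma\in\Cc$ supported in $|x|\le X$ there is $\varphi\in C^\infty(\Ob)$ with $P\varphi=\gamma$, $\varphi|_{\de\Omega}=0$ and
\begin{equation}\label{eq:C2}
\|\varphi\|_{C^2(\Ob)}\le C\|\gamma\|_{C^2},
\end{equation}
where $C$ is locally uniform in $\lambda$. If {\rm(T)} also holds, there is such a solution satisfying, in place of \eqref{eq:C2},
\begin{equation}\label{eq:L2}
\|\varphi\|_{L^\infty}+\F(\varphi)^{1/2}\le C\|\gamma\|.
\end{equation}
\end{proposition}

\begin{proof}
Extend $\gamma$ to a smooth function on $\R^2$ supported in a fixed compact set. We control the $C^2$ norm of the extension for \eqref{eq:C2}, and its $L^2$ norm for \eqref{eq:L2}.

Choose $\eta>0$ such that $d'<c$ on $(-\infty,x_0+2\eta]$ and $d'>-c$ on $[x_0-2\eta,\infty)$. The same $\eta$ works for nearby frequencies. By a partition of unity and the symmetry $x\mapsto-x$, we may suppose that $\gamma$ is supported in $x\le x_1:=x_0+\eta$.

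The function
\[
\varphi_*=\frac1{4\mu^2}\int_{\ell_+}^\infty\int_{\ell_-}^\infty\gamma\ d\ell_-'\,d\ell_+'
\]
is smooth on $\R^2$, solves $P\varphi_*=\gamma$, and vanishes for $x\ge x_1$. Regarding $\varphi_*$ as a function of $(x,y)$, we set, for $x\le x_1+\eta$,
\[
\varphi=\varphi_*+T(\ell_+)-T(\ell_-)-\varphi_*(\ell_-,0).
\]
Whatever $T$ is, $P\varphi=\gamma$ and $\varphi$ vanishes on the lid. It vanishes on the bottom if
\begin{equation}\label{eq:rec}
T(\alpha(x))=T(\beta(x))+h(x),\qquad h(x):=\varphi_*(\beta(x),0)-\varphi_*(x,-d(x)).
\end{equation}
Note that $h=0$ for $x\ge x_1$.

On $(-\infty,x_1+\eta]$ the map $\alpha$ is an increasing diffeomorphism. The map $B=\beta\circ\alpha^{-1}$ is smooth and satisfies $B(t)\ge t+2\min d/c$. It need not be injective, and we never invert it. Put $T=0$ on $[\alpha(x_1),\infty)$, and define $T$ further to the left by
\[
T=T\circ B+h\circ\alpha^{-1}.
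\]
The two prescriptions agree on $[\alpha(x_1),\alpha(x_1+\eta)]$. By induction on intervals of length $2\min d/c$, the function $T$ is smooth and solves \eqref{eq:rec}.

At points of $\Ob$ with $x_1\le x\le x_1+\eta$ we have $\ell_+\ge\alpha(x_1)$ and $\ell_-\ge x_1$, so $\varphi=0$ there. We extend $\varphi$ by zero to the right.

Only boundedly many steps of the induction are needed in a bounded region. For $x<-X$ the solution is periodic in $x$, by \eqref{eq:modes}. This proves \eqref{eq:C2} and the bound on $\|\varphi\|_{L^\infty}$ in \eqref{eq:L2}.

For the flux, note that $|\de_{\ell_\pm}\varphi_*|\le M_\pm(\ell_\pm)$ with $\|M_\pm\|_{L^2(\R)}\lesssim\|\gamma\|$. Under (T), each of the maps $m=\alpha,\beta,B$ has finitely many critical points, and so has bounded multiplicity. Changing variables gives
\[
\int|m'|^2\,|M\circ m|^2\lesssim\int|M|^2 .
\]
Therefore $h$, then $T$, and then $\varphi$ are bounded in $H^1$ on bounded sets by $C\|\gamma\|$. The $H^1$ norm of $\varphi$ over one period in an end controls $\sum n^2|a_n|^2$, and hence $\F(\varphi)$.
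\end{proof}

Limits of damped solutions will first be obtained as continuous linear functionals on $\Cc$. For such a functional, \eqref{eq:weak} makes sense, and it defines the amplitudes $a_n^l,a_n^r$ as before.

\begin{lemma}[Green's formula]\label{lem:green}
Let $\psi$ be a functional satisfying \eqref{eq:weak} with $\F(\psi)<\infty$. If $\varphi\in C^\infty(\Ob)$ vanishes on $\de\Omega$ and $P\varphi=\gamma\in\Cc$, then
\begin{equation}\label{eq:green}
\int_\Omega g\bar\varphi-\langle\psi,\bar\gamma\rangle=i\pi\lambda\mu\,[\psi,\varphi].
\end{equation}
Under {\rm(N)} and {\rm(T)}, $\psi$ belongs to $L^2_{\rm loc}(\Ob)$, and for every $X\ge R$
\begin{equation}\label{eq:locL2}
\|\psi\|_{L^2(\Omega\cap\{|x|<X\})}\le C_X\big(\|g\|+\F(\psi)^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Use the test function $\zeta(x)\bar\varphi$ in \eqref{eq:weak}, where $\zeta\in C_c^\infty(\R)$ equals $1$ on a large interval. The left side of \eqref{eq:green} is then $\mu^2\langle\psi,2\zeta'\de_x\bar\varphi+\zeta''\bar\varphi\rangle$. In the ends, the series \eqref{eq:modes} of $\varphi$ converges in $C^\infty$, so we may compute mode by mode. In the right end,
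\[
\int_{-d_r}^0(\bar\varphi\,\de_x\psi-\psi\,\de_x\bar\varphi)\,dy=i\pi c\sum_nn\,a_n^r(\psi)\overline{a_n^r(\varphi)},
\]
and similarly in the left end. Since $\mu^2c=\lambda\mu$, this gives \eqref{eq:green}. Choosing $\varphi$ as in \eqref{eq:L2} yields $|\langle\psi,\bar\gamma\rangle|\lesssim(\|g\|+\F(\psi)^{1/2})\|\gamma\|$, and the rest follows.
\end{proof}

\subsection{Conservation of the flux}
The next result shows that critical points of finite order neither emit nor absorb energy.

\begin{proposition}[Flux conservation]\label{prop:flux}
Assume {\rm(N)} and {\rm(T)}. Let $\psi$ be a finite-flux weak solution of $P\psi=0$ whose incoming amplitudes decay faster than any power of $|n|$. Then $\psi$ is smooth on $\Ob\setminus\mathcal K$, and $[\psi,\psi]=0$.
\end{proposition}

We need two lemmas, proved in Appendices \ref{app:rays} and \ref{app:rho}.

\begin{lemma}[Rays escape]\label{lem:rays}
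Assume {\rm(N)}. Followed in either direction, a ray has finitely many reflections in any bounded set, and it either ends at a critical point or escapes to infinity.

At a reflection, restricting $\ell_+$ and $\ell_-$ to $\de\Omega$ defines a local diffeomorphism between these two variables. It is increasing if the ray keeps its horizontal direction, and decreasing if the ray reverses it.
\end{lemma}

\begin{lemma}[Invariant weights]\label{lem:rho}
Assume {\rm(N)} and {\rm(T)}. There are nonnegative $\varrho_\pm\in C^\infty(\Ob)$ that are constant along the chords of the family $\pm$, agree on $\de\Omega$, and vanish at every critical point.

Far out in the right end, $\varrho_\pm=T^r(\ell_\pm)$, where $T^r$ has period $2d_r/c$ and all its zeros have finite order. The same holds in the left end with a function $T^l$.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:flux}}

\paragraph{\textbf{Step 1: decomposition into beams.}}
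The form $\de_{\ell_+}\psi\,d\ell_+$ is closed and $\Omega$ is simply connected. Hence $\psi=F_+-F_-$, where $F_\pm$ is constant along the chords of its family. Near a given chord, $F_\pm$ is an $L^2$ function of $\ell_\pm$, which we call its \emph{profile} there. Different chords on the same line may carry different profiles. After adding constants to $\Phi^l$ and $\Phi^r$, these are the profiles in the ends.

Let $\varphi$ in \eqref{eq:weak} be supported near a non-critical boundary point, where the outer normal is $(n_1,n_2)$. Integration by parts gives
\[
\int_{\de\Omega}(F_+-F_-)(\mu^2n_1^2-\lambda^2n_2^2)\,\de_n\varphi=0 .
\]
The middle factor does not vanish. Thus $F_+=F_-$ almost everywhere on $\de\Omega$.

\medskip
\paragraph{\textbf{Step 2: propagation along rays.}}
Say that a profile has \emph{sign} $\pm$ at a point if, after localization near that point, its Fourier transform decays rapidly as $\xi\to\mp\infty$. By hypothesis, $\Phi^r$ has sign $+$ and $\Phi^l$ has sign $-$ everywhere.

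A local diffeomorphism preserves $H^{1/2}$. It preserves the sign if it is increasing, and reverses the sign if it is decreasing; this is the invariance of the wave front set \cite[Theorem 8.2.4]{Ho}. By Step 1 and Lemma \ref{lem:rays}, we obtain the following rule.

\smallskip
\noindent$(\ast)$ \emph{Suppose that a ray, followed from a given chord, escapes to infinity. Then the profile at that chord is locally $H^{1/2}$. It has sign $+$ if the chord is traversed to the right, and sign $-$ if it is traversed to the left.}
\smallskip

A regular ray escapes in both directions, so its profiles have both signs and are smooth. Hence $F_\pm$ is smooth up to the boundary near each regular chord of its family, and $\psi$ is smooth off $\mathcal K$.

\medskip
\paragraph{\textbf{Step 3: removing the singular rays.}}
Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\Theta_M:\mathbb C\to\mathbb C$ be smooth and bounded, equal to the identity on the disc of radius $M$, and Lipschitz uniformly in $M$. For $\delta>0$ set
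\[
\omega_\pm=\chi(\varrho_\pm/\delta)\,\overline{\Theta_M(F_\pm)}\,dF_\pm .
\]
By Lemma \ref{lem:rho}, $\varrho_\pm$ vanishes at the critical points and on all singular chords of its family. So $\omega_\pm$ is a smooth one-form on $\Ob$. It is closed, because locally it involves only the variable $\ell_\pm$. Moreover $\omega_+-\omega_-$ restricts to zero on $\de\Omega$.

By Stokes' theorem, $\omega_+-\omega_-$ has the same integral over a vertical section in the far right as over one in the far left. On such a section, $\ell_+$ and $\ell_-$ together sweep out one period. Therefore
\begin{equation}\label{eq:stokes}
\int_{\rm period}\chi(T^r/\delta)\,\overline{\Theta_M(\Phi^r)}\,d\Phi^r=\int_{\rm period}\chi(T^l/\delta)\,\overline{\Theta_M(\Phi^l)}\,d\Phi^l .
\end{equation}
We read both sides as pairings between $H^{1/2}$ and $H^{-1/2}$.

Let $T$ and $\Phi$ denote the functions in one of the ends. Near a zero of $T$ of order $m$, the function $1-\chi(T/\delta)$ is supported in an interval of length $O(\delta^{1/m})$ and has derivative $O(\delta^{-1/m})$. By interpolation between $L^2$ and $H^1$, it is bounded in $H^{1/2}$ uniformly in $\delta$.

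Since $H^{1/2}\cap L^\infty$ is an algebra, $\chi(T/\delta)\Theta_M(\Phi)$ is bounded in $H^{1/2}$ for fixed $M$. It converges to $\Theta_M(\Phi)$ in $L^2$ as $\delta\to0$, and hence weakly in $H^{1/2}$. In the same way, $\Theta_M(\Phi)\rightharpoonup\Phi$ in $H^{1/2}$ as $M\to\infty$.

Taking these two limits in \eqref{eq:stokes} gives $\frac{i\pi}2\sum n|a_n^r|^2=\frac{i\pi}2\sum n|a_n^l|^2$, which says that $[\psi,\psi]=0$. \qed

\section{The damped system}\label{sec:damp}

\subsection{Consistency}
In this section $(\psi,b)$ solves \eqref{eq:w1}--\eqref{eq:w2}, and $\lambda$ stays in a compact subset of $(0,1)$. The first result needs no hypothesis on the slope.

\begin{proposition}[Consistency]\label{prop:cons}
In both regimes, for small $\eps$ and every $\varphi\in H^2(\Omega)$ with trace in $H^1(\de\Omega)$,
\begin{equation}\label{eq:cons}
\Big|\int_\Omega\psi P\varphi-\int_\Omega g\varphi\Big|\lesssim\big(\D^{1/2}+\|f\|_{C^1}\big)\big(\eps^{1/2}\|\varphi\|_{H^2(\Omega)}+\eps^{-1/2}\|\varphi\|_{H^1(\de\Omega)}\big).
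\end{equation}
\end{proposition}

\begin{proof}
Denote by $E(\varphi)$ the expression inside the absolute value. Since $\psi\in H_0^1$,
\[
E(\varphi)=\int_\Omega\big(\lambda^2\nabla\psi\cdot\nabla\varphi-\de_x\psi\,\de_x\varphi-g\varphi\big).
\]
For $\varphi$ admissible in \eqref{eq:w1}, take $q=\de_x\varphi$ in \eqref{eq:w2} and eliminate $\int b\,\de_x\varphi$. This gives
\begin{equation}\label{eq:elim}
\int_\Omega\big(z^2\nabla\psi\cdot\nabla\varphi-\de_x\psi\,\de_x\varphi+iz(\curl f)\varphi\big)=\int_\Omega\big(\kappa\nabla b\cdot\nabla\de_x\varphi-iz\nu\Delta\psi\,\Delta\varphi\big).
\end{equation}

\emph{Regime} (F). Here $\|\nabla\psi\|\le\eps^{-1/2}\D^{1/2}$ and $|z-\lambda|=\eps$. Put $N=\|\nabla\psi\|+\|f\|_{C^1}$. Then $|E(\varphi)|\lesssim N\|\varphi\|_{H^1}$ for every $\varphi$, and \eqref{eq:elim} improves this to $\eps N\|\varphi\|_{H^1}$ on $H^1_0$. Write $\varphi=\varphi_1+(\varphi-\varphi_1)$, where $\varphi_1$ has the same trace as $\varphi$ and $\|\varphi_1\|_{H^1}\lesssim\|\varphi\|_{H^1(\de\Omega)}$. The two bounds give \eqref{eq:cons}.

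\emph{Regime} (V). Here $\|\psi\|_{H^2}\lesssim\eps^{-1}\D^{1/2}$. By \eqref{eq:elim} and $\kappa\le\kappa_0\nu$,
\begin{equation}\label{eq:E1}
|E(\varphi)|\lesssim\eps\,\D^{1/2}\|\varphi\|_{H^2}\qquad\text{for }\varphi\in H^2_0 .
\end{equation}
Since $\psi\in H^2_0$, we also have $E(\varphi)=\int(P\psi-g)\varphi$. Hence
\begin{equation}\label{eq:E2}
|E(\varphi)|\lesssim\big(\eps^{-1}\D^{1/2}+\|f\|_{C^1}\big)\|\varphi\|\qquad\text{for }\varphi\in H^2 .
\end{equation}

Let $\vartheta\in C_c^\infty(-1,1)$ equal $1$ near $0$, and define the boundary layer
\[
\varphi_{\rm BL}=\big(\vartheta(y/\eps)+\vartheta((y+d)/\eps)\big)\varphi .
\]
Then $\varphi-\varphi_{\rm BL}\in H^2_0$. Let $S$ be the set of points at vertical distance less than $\eps$ from $\de\Omega$. One-dimensional estimates on vertical segments give
\[
\|\nabla\varphi\|_{L^2(S)}\lesssim\eps^{1/2}\|\varphi\|_{H^2},\qquad\|\varphi\|_{L^2(S)}\lesssim\eps^{1/2}\|\varphi\|_{L^2(\de\Omega)}+\eps^{3/2}\|\varphi\|_{H^2}.
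\]
Consequently
\[
\eps^{-1}\|\varphi_{\rm BL}\|+\eps\|\varphi_{\rm BL}\|_{H^2}\lesssim\eps^{1/2}\|\varphi\|_{H^2}+\eps^{-1/2}\|\varphi\|_{L^2(\de\Omega)} .
\]
Apply \eqref{eq:E1} to $\varphi-\varphi_{\rm BL}$ and \eqref{eq:E2} to $\varphi_{\rm BL}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bounds}}
Let $\varphi$ be the solution of $P\varphi=\gamma$ satisfying \eqref{eq:C2}. For $|x|>X$ it equals $\Phi(\ell_+)-\Phi(\ell_-)$, with $\Phi=\Phi^l$ or $\Phi^r$ periodic and of mean zero. Since $\Phi'=\frac c2\de_y\varphi(\cdot,0)$, we have $\|\Phi\|_{C^2}\lesssim\|\gamma\|_{C^2}$.

Take $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. For small $\eps$, define $\varphi_\eps\in\Cc$ by replacing each profile $\Phi(t)$ by $\chi(\eps t)\Phi(t)$ in the region $|x|>X$. The localized profiles still define beams, so $P\varphi_\eps=\gamma$ exactly.

The function $\varphi_\eps$ is supported in $|x|\lesssim1/\eps$. Its trace vanishes except on the flat parts of the bottom, where it equals
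\[
\big(\chi(\eps\alpha(x))-\chi(\eps\beta(x))\big)\,\Phi(\beta(x)).
\]
This is $O(\eps\|\gamma\|_{C^2})$ in $C^1$. Therefore
\[
\eps^{1/2}\|\varphi_\eps\|_{H^2(\Omega)}+\eps^{-1/2}\|\varphi_\eps\|_{H^1(\de\Omega)}+\|\varphi_\eps\|_{L^\infty}\lesssim\|\gamma\|_{C^2},
\]
and \eqref{eq:cons} gives
\[
\Big|\int_\Omega\psi\gamma\Big|\lesssim\big(\D^{1/2}+\|f\|_{C^1}\big)\|\gamma\|_{C^2}.
\]
Choose $\gamma=\overline{\curl f}$. By \eqref{eq:energy}, $\D\lesssim(\D^{1/2}+\|f\|_{C^1})\|f\|_{C^3}$. Both bounds in \eqref{eq:bounds} follow.

We turn to the spectrum. Define $\psi_f\in H^1_0$ by $-\Delta\psi_f=\curl f$. These functions are dense in $H^1_0$. In regime (F), equation \eqref{eq:elim} reads $(\mathsf P-z^2)\psi=iz\psi_f$. Hence
\[
\big\langle(\mathsf P-z^2)^{-1}\psi_f,\psi_f\big\rangle_{H^1_0}=\frac1{iz}\int_\Omega\psi\,\overline{\curl f}.
\]
By \eqref{eq:bounds}, this stays bounded as $\sigma\downarrow0$, locally uniformly on the open set of frequencies satisfying (N). By Stone's formula, the spectral measure of $\psi_f$ has a locally bounded density on the corresponding set of squares. Density of the $\psi_f$ gives absolute continuity there.

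For a ridge this set is $(0,1)$, so only $0$ and $1$ remain. An eigenfunction for one of these values would satisfy $\de_x\psi=0$ or $\de_y\psi=0$. Its extension by zero would be an $L^2(\R^2)$ function independent of one variable, and would vanish. \qed

\subsection{Damping selects outgoing waves}

\begin{proposition}\label{prop:out}
Assume {\rm(N)} at $\lambda$, and let $(\psi_j,b_j)$ be as in Theorem \ref{thm:limit}. Along a subsequence, $\psi_j$ converges on $\Cc$ to a continuous functional $\psi$ satisfying \eqref{eq:weak}. Its incoming amplitudes vanish, and for every $X\ge R$
\begin{equation}\label{eq:fatou}
\frac{\pi\mu}2\F(\psi)\le\liminf_j\int_{\Omega\cap\{|x|>X\}}e(\psi_j,b_j)<\infty .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:bounds}, $\D_j$ is bounded and $\psi_j$ is locally bounded in the dual of $C^2$. So a subsequence converges, and \eqref{eq:cons} shows that the limit satisfies \eqref{eq:weak}. By symmetry it suffices to study the right end. Write $I=(-d_r,0)$.

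\medskip
\noindent\textbf{Step 1: strong convergence after smoothing in $x$.}
Let $K\in C_c^\infty(\R)$, and let $*$ denote convolution in $x$. Take $x$ so large that $K(x-\cdot)$ is supported in $(R,\infty)$. Let $\mathsf G$ be the inverse of $\de_y^2$ on $I$ with Dirichlet conditions.

For $v\in L^2(I)$, apply \eqref{eq:cons} to $\varphi(x',y)=K(x-x')\,\mathsf Gv(y)$. With $c_j=c(\lambda_j)$, this gives
\[
\int_I(K*\psi_j)(x,\cdot)\,v=c_j^{-2}\int_I(K''*\psi_j)(x,\cdot)\,\mathsf Gv+O\big(\eps_j^{1/2}\|v\|_{L^2(I)}\big).
\]
Applying this identity once more, we may replace the main term by $c_j^{-4}\int_I(K''''*\psi_j)(x,\cdot)\,\mathsf G^2v$.

The operator $\mathsf G^2:L^2(I)\to C^2(\bar I)$ is compact. A bounded, pointwise convergent sequence of functionals converges uniformly on compact sets. Hence $(K*\psi_j)(x,\cdot)$ converges in $L^2(I)$, with bounds that are locally uniform in $x$. Replacing $K$ by $K'$ gives the same conclusion for the $x$-derivative.

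\medskip
\noindent\textbf{Step 2: isolating one mode.}
Let $L=2d_r/c$, and let $\rho\in C_c^\infty(-1,1)$ be a probability density. Put
\[
K_n=\rho*\big(L^{-1}\mathbf 1_{[0,L]}(t)\,e^{ik_nt}\big),\qquad\widehat K(\xi)=\int K(t)e^{-i\xi t}\,dt .
\]
Then $\widehat K_n(k_m)=\widehat\rho(k_n)\delta_{nm}$. Parseval's identity on $[0,L]$ gives $\sum_n|\widehat K_n(\xi)|^2\le1$ for all $\xi$.

Fix $n\neq0$ and set $(w,v)=K_n*(\psi_j,b_j)$. The system is translation invariant in the end, so $(w,v)$ solves it with zero force for $x>R+L+1$. By Step 1, as $j\to\infty$,
\[
w\to\widehat\rho(k_n)\,a_n^r\,e^{ik_nx}\sin(k_ny/c)\quad\text{in }L^2_{\rm loc},
\]
together with its $x$-derivative.

\medskip
\noindent\textbf{Step 3: the energy balance for this mode.}
Let $\zeta(x)$ be smooth and nondecreasing, equal to $0$ for $x\le X+L+2$ and to $1$ for large $x$. Test the equations for $(w,v)$ with $\varphi=\zeta\bar w$ and $q=\zeta\bar v$, add, and take real parts. Omitting the index $j$, we get
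\begin{equation}\label{eq:bal}
\int\zeta\,e(w,v)=\Re\int\zeta'(iz\,\de_xw+v)\bar w-\Re\int\Big(\nu\Delta w\,(2\zeta'\de_x\bar w+\zeta''\bar w)+\kappa\zeta'\bar v\,\de_xv\Big).
\end{equation}

The last integral vanishes in regime (F). In regime (V), $\nu^{1/2}\Delta w$ and $\kappa^{1/2}\nabla v$ are bounded in $L^2$ on $x>R+L+1$, while $w$ and $\de_xw$ are locally bounded in $L^2$. The function $v$ is also locally bounded in $L^2$. Indeed, for a real cutoff $\eta(x)$, the imaginary part of \eqref{eq:w2} with $q=\eta^2\bar v$ gives
\[
\lambda\|\eta v\|\le\|\eta\,\de_xw\|+2\kappa\|\eta'\de_xv\|.
\]
So the last integral in \eqref{eq:bal} tends to zero.

Next, \eqref{eq:w2} with $q=\zeta'\bar w$ gives
\[
iz\int\zeta'v\bar w=\int\zeta'\bar w\,\de_xw+\kappa\int\nabla v\cdot\nabla(\zeta'\bar w).
\]
The term with $\kappa$ occurs only in regime (V). There $\|\nabla(\zeta'w)\|^2\le\|\zeta'w\|\,\|\Delta(\zeta'w)\|\lesssim\nu^{-1/2}$, so this term is $O(\nu^{1/4})$. Passing to the limit in \eqref{eq:bal}, we find
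\begin{equation}\label{eq:mode}
\lim_j\int\zeta\,e\big(K_n*(\psi_j,b_j)\big)=\frac{\mu^2}\lambda\lim_j\Im\int\zeta'\bar w\,\de_xw=\frac{\pi\mu}2\,n\,|\widehat\rho(k_n)|^2|a_n^r|^2 .
\end{equation}

The left side is nonnegative, and we can choose $\rho$ with $\widehat\rho(k_n)\ne0$. Thus $a_n^r=0$ for $n<0$.

Now sum \eqref{eq:mode} over $1\le n\le N$. Apply Plancherel's theorem in $x$ to the fields appearing in $e(\psi_j,b_j)$, multiplied by $\mathbf 1_{x>X}$. Since $\sum|\widehat K_n|^2\le1$, the sum is at most $\liminf_j\int_{x>X}e(\psi_j,b_j)$. Let $\rho$ tend to the Dirac mass and then let $N\to\infty$. Adding the same inequality for the left end gives \eqref{eq:fatou}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rad}}
$(i)$ Proposition \ref{prop:out} and Lemma \ref{lem:green} provide an outgoing solution. Let $\psi$ be the difference of two outgoing solutions. By Proposition \ref{prop:flux}, $\F(\psi)=[\psi,\psi]=0$. Then $\psi=0$ by \eqref{eq:locL2}.

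Let $\varphi$ be a smooth solution of $P\varphi=g$, from Proposition \ref{prop:smooth}. Proposition \ref{prop:flux} applies to $\psi_\lambda-\varphi$. It shows that $\psi_\lambda$ is smooth off $\mathcal K$, and that
\[
[\psi_\lambda,\psi_\lambda]=2\Re[\psi_\lambda,\varphi]-[\varphi,\varphi].
\]
By \eqref{eq:green},
\[
\pi\lambda\mu\Re[\psi_\lambda,\varphi]=\Im\int g\bar\varphi+\Im\int g\overline{\psi_\lambda},\qquad\pi\lambda\mu[\varphi,\varphi]=2\Im\int g\bar\varphi .
\]
These three identities give \eqref{eq:conv}.

$(ii)$ Uniqueness follows from $(i)$. Suppose first that only finitely many incoming amplitudes are nonzero, and let $\psi_{\rm in}$ be the corresponding sum of modes in the two ends. Let $\zeta(x)$ vanish near $[-R,R]$ and equal $1$ for large $|x|$. Add to $\zeta\psi_{\rm in}$ the outgoing solution with right-hand side $-P(\zeta\psi_{\rm in})$. The sum $\psi$ is the required solution.

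By Proposition \ref{prop:flux}, $[\psi,\psi]=0$, so the map is isometric on such data. By \eqref{eq:locL2}, the construction extends by continuity to all data. Complex conjugation preserves finite-flux solutions of $P\psi=0$ and exchanges incoming with outgoing amplitudes. Hence the isometry is onto. \qed

\subsection{Proof of Theorem \ref{thm:limit} and Corollary \ref{cor:rate}}
By Proposition \ref{prop:out}, Lemma \ref{lem:green} and uniqueness, every subsequence of $(\psi_j)$ has a further subsequence converging to $\psi_\lambda$. So the whole sequence converges. Since $\curl f=ig/\lambda$, identity \eqref{eq:energy} gives $\D_j\to\mathcal C(\lambda)$.

By \eqref{eq:fatou} and \eqref{eq:conv}, the dissipation in $|x|>X$ has lower limit at least $\mathcal C(\lambda)$ for every $X\ge R$. The dissipation in $|x|<X$ therefore tends to zero. This proves the theorem.

For the corollary, write the undamped equations as $\de_tU+iHU=e^{-i\lambda t}U_f$. Here $U=(u,b)$, the operator $H$ is bounded and self-adjoint on the $L^2$ space of pairs with $u$ solenoidal and tangent to $\de\Omega$, and $U_f$ is the projection of $(f,0)$ on this space. Let $m$ be the spectral measure of $U_f$. In regime (F),
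\[
\D=\int\frac{\sigma\,dm(\omega)}{\sigma^2+(\omega-\lambda)^2}.
\]
Conditions (N) and (T) are open, and Theorem \ref{thm:limit} allows $\lambda_j$ to vary. So, near the given frequency, this Poisson integral converges locally uniformly to $\mathcal C$ as $\sigma\downarrow0$. Thus $m$ has the continuous density $\mathcal C/\pi$ there. By the properties of the Fej\'er kernel,
\[
\|U(t)\|^2=\int\frac{4\sin^2((\omega-\lambda)t/2)}{(\omega-\lambda)^2}\,dm(\omega)=2\,\mathcal C(\lambda)\,t+o(t). \qquad\qed
\]

\section{Beams emitted at a grazing point}\label{sec:graze}
We prove Theorem \ref{thm:beam}. The function $\beta$ has a nondegenerate minimum at $x_*$. Choose a smooth increasing coordinate $\theta$ on the bottom, near $\mathbf x_*$, such that $s=-\theta^2$ there. Since $\alpha'(x_*)>0$, we may also regard $\theta$ as an increasing function of $\ell_+$.

\medskip
\paragraph{\textbf{Step 1: three profiles.}}
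Let $\varphi$ be a smooth solution of $P\varphi=g$, and write $\psi_\lambda-\varphi=F_+-F_-$ as in the proof of Proposition \ref{prop:flux}. Near $\mathbf x_*$ we have $F_+=Y(\theta)$, while $F_-=V_r(s)$ for $x>x_*$ and $F_-=V_l(s)$ for $x<x_*$. Chords with $s>0$ pass above $\mathbf x_*$, and $F_+=F_-$ on the bottom. Therefore
\begin{equation}\label{eq:glue}
V_r(s)=V_l(s)\ \ (s>0),\qquad Y(\theta)=V_r(-\theta^2)\ \ (\theta>0),\qquad Y(\theta)=V_l(-\theta^2)\ \ (\theta<0).
\end{equation}

The transversal chord leaves $\mathbf x_*$ to the left, and $s$ is a decreasing function of $\ell_-$. The three rays escape because $\mathbf x_*$ is isolated. By rule $(\ast)$, the three profiles are $H^{1/2}$ near $0$. In the variables $\theta$ and $s$, the profiles $Y$ and $V_r$ have sign $-$, and $V_l$ has sign $+$.

\medskip
\paragraph{\textbf{Step 2: gluing.}}
An $H^{1/2}$ profile of sign $-$ is locally the sum of two terms. The first is the boundary value of a holomorphic function with finite Dirichlet integral in the lower half-plane. The second is smooth, and we extend it almost analytically.

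In this way $Y$ and $V_r$ extend to a lower half-disc as $H^1$ functions whose $\bar\de$-derivatives are smooth and vanish to infinite order on the real axis. Likewise $V_l$ extends to an upper half-disc. For small complex $\theta$, put
\[
W(\theta)=\begin{cases}Y(\theta),&\Im\theta<0,\\ V_r(-\theta^2),&0<\arg\theta<\pi/2,\\ V_l(-\theta^2),&\pi/2<\arg\theta<\pi .\end{cases}
\]
The Dirichlet integral is conformally invariant, so $W$ is $H^1$ in each sector. By \eqref{eq:glue} the traces match, so $W$ is $H^1$ in a disc.

The function $\bar\de W$ is smooth in each closed sector and vanishes to infinite order on the three dividing half-lines. It is therefore smooth in the disc. By elliptic regularity $W$ is smooth, and its Taylor series at $0$ contains only powers of $\theta$.

In particular $Y$ is smooth. Splitting it into even and odd parts, we write $Y(\theta)=A_0(-\theta^2)+i\theta A(-\theta^2)$ with $A_0$ and $A$ smooth. For $s<0$, \eqref{eq:glue} gives
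\[
V_r=A_0(s)-A(s)(s-i0)^{1/2},\qquad V_l=A_0(s)-A(s)(s+i0)^{1/2}.
\]
For $s>0$ both profiles equal $W(i\sqrt s)$. This has the same Taylor series in $\sqrt s$ as $A_0(s)-A(s)\sqrt s$. The difference, extended by zero to $s<0$, is thus a smooth function of $s$. This proves \eqref{eq:sqrt}.

\medskip
\paragraph{\textbf{Step 3: the coefficient can be nonzero.}}
Let $\chi$ be a cutoff with small support, equal to $1$ near $0$. The profiles
\[
V_r=\chi(s)(s-i0)^{1/2},\qquad V_l=\chi(s)(s+i0)^{1/2},\qquad Y=-i\theta\,\chi(-\theta^2)
\]
satisfy \eqref{eq:glue}. Transport them along the three rays to infinity, imposing $F_+=F_-$ at each reflection.

The functions $F_\pm$ obtained are continuous and locally $W^{1,1}$, and $\psi^\sharp=F_+-F_-$ vanishes on $\de\Omega$. For a test function $\varphi$ as in \eqref{eq:weak}, the integral $\int\psi^\sharp P\varphi$ is a constant multiple of $\int(dF_++dF_-)\wedge d\varphi$. This vanishes by Stokes' theorem. So $\psi^\sharp$ is a weak solution of $P\psi^\sharp=0$.

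By Lemma \ref{lem:rays}, the profiles of $\psi^\sharp$ in the ends are in $H^{1/2}$, with sign $+$ on the right and sign $-$ on the left. Its incoming part $\psi_{\rm in}$ is therefore smooth. With $\zeta$ as in the proof of Theorem \ref{thm: rad}$(ii)$, the function $\psi^\sharp-\zeta\psi_{\rm in}$ is the outgoing solution for $g=-P(\zeta\psi_{\rm in})\in\Cc$. For this solution $A(0)=-1$.

Finally, if $A(0)\ne0$, then $|\nabla\psi_\lambda|\gtrsim s^{-1/2}$ for small $s>0$ near $\mathbf x_*$, and this is not square integrable. If a subsequence of the damped solutions had bounded gradient in $L^2$ near $\mathbf x_*$, so would its limit $\psi_\lambda$. The theorem follows. \qed

\appendix
\section{Proof of Lemma \ref{lem:rays}}\label{app:rays}
At a point of the lid or a subcritical point of the bottom, one chord lies to the left and the other to the right. The ray keeps its horizontal direction. At a point where $d'<-c$ both chords lie to the left, and where $d'>c$ both lie to the right. In these cases the ray reverses its direction.

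The transition from $\ell_+$ to $\ell_-$ is the identity on the lid. On the bottom its derivative is $\beta'/\alpha'=(c+d')/(c-d')$, which is positive exactly when $|d'|<c$. This proves the second assertion.

Suppose that a ray reverses at a point where $d'<-c$. By (N) this point lies in $x<x_0$, and the ray then travels to the left. A second reversal would need a point further left with $d'>c$, which (N) forbids. The other case is symmetric. So a ray reverses at most once.

If a chord has both endpoints on the bottom, it leaves its upper endpoint downwards. That endpoint is therefore critical or supercritical. It follows that all but finitely many chords of a ray join the lid to the bottom, and each of those has horizontal length at least $\min d/c$. This proves the first assertion. \qed

\section{Proof of Lemma \ref{lem:rho}}\label{app:rho}
By (N), $B=\beta\circ\alpha^{-1}$ is defined on a neighborhood of $(-\infty,\alpha(x_0)]$, and $B^\flat=\alpha\circ\beta^{-1}$ on a neighborhood of $[\beta(x_0),\infty)$. They move points to the right and to the left respectively, by at least $2\min d/c$. Let $Z$ be the finite set consisting of:
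\begin{itemize}
\item the points $\alpha(x_0)$ and $\beta(x_0)$;
\item for each critical point $x_c<x_0$, the first iterate of $\alpha(x_c)$ under $B$ that lies in $[\alpha(x_0),\infty)$;
\item for each critical point $x_c>x_0$, the first iterate of $\beta(x_c)$ under $B^\flat$ that lies in $(-\infty,\beta(x_0)]$.
\end{itemize}

Start from the polynomial $T_*(t)=\prod_{t'\in Z}(t-t')^2$. Near $\beta(x_0)$, both $T_*$ and $T_*\circ B^\flat$ are nonnegative and have only one zero, which is a double zero at $\beta(x_0)$. Interpolating between them with a cutoff, we obtain a smooth $T_0\ge0$ with double zeros on $Z$, no other zeros, and $T_0\circ\alpha=T_0\circ\beta$ near $x_0$.

Define $T^l$ and $T^r$ inductively by
\begin{align*}
T^l&=T_0\ \text{ on }[\alpha(x_0),\infty),&T^l&=T^l\circ B\ \text{ on }(-\infty,\alpha(x_0)),\\
T^r&=T_0\ \text{ on }(-\infty,\beta(x_0)],&T^r&=T^r\circ B^\flat\ \text{ on }(\beta(x_0),\infty).
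\end{align*}
Both are smooth, and both equal $T_0$ near $[\alpha(x_0),\beta(x_0)]$. Locally each is the composition of $T_0$ with an iterate of $B$ or $B^\flat$. By (T), the derivatives of $B$ and $B^\flat$ vanish only to finite order, so all zeros of $T^l$ and $T^r$ have finite order. Far out in the ends, $B$ and $B^\flat$ are translations by one period, so $T^l$ and $T^r$ are periodic there.

Set $\varrho_\pm=T^l(\ell_\pm)$ for $x\le x_0$ and $\varrho_\pm=T^r(\ell_\pm)$ for $x\ge x_0$. The two formulas agree near $x=x_0$, so $\varrho_\pm$ is smooth and constant along the chords of its family. We have $\varrho_+=\varrho_-$ on the lid because $\ell_+=\ell_-$ there, and on the bottom by the inductive definitions. By the choice of $Z$, both functions vanish at the critical points. \qed

\end{document}
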